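\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Im{\mathop{\mathrm{Im}}\nolimits}
\def\R{{\mathbb R}}
\def\F{{\mathcal F}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\ep{{\varepsilon}}

\title[Non-uniqueness for the defocusing NLS]{Non-uniqueness in the final state problem and the Cauchy problem for the defocusing nonlinear Schr\"odinger equation below the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a solution of the one-dimensional defocusing nonlinear Schr\"odinger equation $i\partial_tu+\frac12\partial_x^2u=|u|^{2\sigma}u$ is not determined by its scattering state. For every short-range mass-subcritical power $1<\sigma<2$ and every $N$, there is a dense set of states $u_+\in L^2$ to each of which at least $N$ different global solutions scatter. These states belong to every weighted space below the scaling critical one. For every mass-supercritical power $\sigma>2$, the same construction gives non-uniqueness of mass-conserving solutions to the Cauchy problem in $C([0,T];H^s)$, for all $0\le s<1/2-1/\sigma$. Both results come from large self-similar solutions which have the same trace at the singular time but different winding numbers. The proof uses no external force, no spectral assumption and no numerical computation.
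\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu-H_0u=|u|^{2\sigma}u,\qquad x\in\R,\qquad H_0=-\frac12\frac{d^2}{dx^2}.
\end{equation}
For $\sigma<2$ it is globally well-posed in $L^2(\R)$ by \cite{Tsutsumi}. The final state problem (FSP) asks for a solution with prescribed behavior as $t\to\infty$. In the short-range case $\sigma>1$, the prescribed behavior is
\begin{equation}\label{scat}
\|u(t)-e^{-itH_0}u_+\|_{L^2}\to0,\qquad t\to\infty,
\end{equation}
while for $\sigma\le1$ the free solution has to be modified \cite{Strauss,Barab}. The wave operator $W_+:u_+\mapsto u(0)$ is defined when the FSP has exactly one solution.

The FSP is well understood for sufficiently localized states. In the cubic case, modified wave operators were constructed by Ozawa \cite{Ozawa} for small data; see also \cite{HN}. Kawamoto and Mizutani \cite{KM} removed the smallness for $u_+\in\F H^{1+\ep}$, by means of an energy estimate for the equation linearized around the asymptotic profile. Shen and Wu \cite{SW} then reached $u_+\in\F H^s$, $s>d/2$, for the critical power of either sign in dimensions $d\le3$, and some lower powers are treated in \cite{KM2}. For short-range powers, wave operators exist in weighted spaces down to the scaling critical weight \cite{CW92,GOV,NO}; see also \cite{GSWY}. In each of these works the solution is unique in a suitable class, however large the data are.

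Less is known on $L^2$, the natural space for \eqref{scat}. Nakanishi \cite{Nakanishi} proved by compactness that in dimensions $d\ge3$ the FSP has a solution for every $u_+\in L^2$ and every short-range mass-subcritical power; see \cite{HT} for $d=2$. This method leaves uniqueness open. Murphy \cite{Murphy} and Nakanishi and Yamamoto \cite{NY} obtained uniqueness, in suitable classes, for almost every randomized final state. To our knowledge it has remained undecided, in any dimension, whether two different solutions can scatter to the same free wave.

There is a parallel question for the Cauchy problem (CP). For $\sigma>2$, equation \eqref{NLS} is locally well-posed in $H^s$ when $s\ge1/2-1/\sigma$, by \cite{CW90}. Below this exponent there is norm inflation and loss of regularity \cite{CCT,AC}, but these phenomena do not produce two solutions with the same datum. The non-uniqueness theorem of Christ \cite{Christ} concerns generalized solutions on the torus, for which the nonlinearity is defined by a limiting procedure.

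We prove that uniqueness fails in both problems as soon as the data lie below the scaling regularity.

\subsection{Main results}
For $\sigma\in(1,2)\cup(2,\infty)$ we set
\begin{equation}\label{b}
b=\begin{cases}1-1/\sigma,&1<\sigma<2,\\ 1/\sigma,&\sigma>2,\end{cases}
\qquad s_\sigma=\frac12-b=\Big|\frac12-\frac1\sigma\Big|,\qquad \kappa=\frac14-\frac b2 .
\end{equation}
Thus $0<b<1/2$ and $0<\kappa<1/4$. The scaling critical space is $\F\dot H^{s_\sigma}$ for the FSP if $1<\sigma<2$, and $\dot H^{s_\sigma}$ for the CP if $\sigma>2$.

For $A,\omega>0$, let $\mathscr D_{A,\omega}$ be the set of compactly supported functions which are smooth on $\R\setminus\{0\}$ and equal to
\[
\varphi_0(x)=A|x|^{-b-2i\omega}
\]
in some neighborhood of the origin. For $0\le s<s_\sigma$, this set is a dense subset of $H^s(\R)$. Indeed, $\varphi_0\in H^s_{\rm loc}$, a cutoff of $\varphi_0$ to a shrinking neighborhood of $0$ tends to zero in $H^s$, and $C_c^\infty(\R\setminus\{0\})$ is dense in $H^s$.

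\begin{theorem}\label{theorem_1}
Let $1<\sigma<2$ and $N\in\mathbb N$. There exist $A,\omega>0$ with the following property. If the complex conjugate of $\widehat{u_+}$ belongs to $\mathscr D_{A,\omega}$, then \eqref{NLS} has $N$ pairwise distinct global solutions
\[
u_1,\dots,u_N\in C(\R;L^2(\R))\cap L^4_{\rm loc}(\R;L^\infty(\R)),
\]
each of which satisfies \eqref{scat}. In particular, for every $0\le s<s_\sigma$, the final states with at least $N$ solutions are dense in $\F H^s(\R)$.
\end{theorem}

\begin{theorem}\label{theorem_2}
Let $\sigma>2$ and $N\in\mathbb N$. There exist $A,\omega>0$ with the following property. For every $\varphi\in\mathscr D_{A,\omega}$ there are $T>0$ and $N$ solutions $u_1,\dots,u_N$ of \eqref{NLS} with $u_m(0)=\varphi$ and
\[
u_m\in\bigcap_{0\le s<s_\sigma}C([0,T];H^s(\R)),
\]
no two of which coincide on any interval $[0,T']$, $T'>0$. They conserve the mass and satisfy $\|u_m(t)\|_{L^\infty}\lesssim t^{-1/(2\sigma)}$ and $|u_m|^{2\sigma}u_m\in L^1((0,T)\times\R)$.
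\end{theorem}

\begin{remark}$ $
\begin{itemize}
\item[(1)] The solutions in Theorem \ref{theorem_1} belong to the class in which the CP is well-posed. Their initial values $u_m(0)\in L^2$ are therefore distinct. So the map $u(0)\mapsto u_+$ is not injective, and \eqref{scat} does not define a wave operator on $L^2$, nor on any neighborhood of zero in $\F H^s$ with $s<s_\sigma$.
\item[(2)] The exponent $s_\sigma$ is the threshold in both theorems. For $s\ge s_\sigma$ one has existence and uniqueness in Strichartz classes, by \cite{NO} for the FSP and by \cite{CW90} for the CP.
\item[(3)] If the datum is even, the construction yields solutions which are not even.
\item[(4)] We do not treat the borderline powers $\sigma=1$ and $\sigma=2$, nor higher dimensions. The data in Theorem \ref{theorem_2} have infinite energy.
\end{itemize}
\end{remark}

\subsection{Idea of the proof}
As in \cite{KM}, we handle the FSP by the pseudo-conformal transform
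\begin{equation}\label{pseudo}
u(t,x)=(it)^{-1/2}e^{ix^2/(2t)}\,\overline{v(1/t,x/t)}.
\end{equation}
It turns \eqref{scat} into the condition $v(t)\to\overline{\widehat{u_+}}$ in $L^2$ as $t\to+0$. Both theorems then become statements on the initial value problem at $t=0$ for
\begin{equation}\label{v}
(i\partial_t-H_0)v=t^{-a}F(v),\qquad F(v)=|v|^{2\sigma}v,\qquad a=1-b\sigma,
\end{equation}
since $a=2-\sigma$ if $1<\sigma<2$ and $a=0$ if $\sigma>2$. The function
\begin{equation}\label{ss}
v_{\rm s}(t,x)=t^{-b/2-i\omega}Q(x/\sqrt t)
\end{equation}
solves \eqref{v} if and only if
\begin{equation}\label{Q}
\tfrac12Q''-\tfrac i2(yQ'+bQ)+\omega Q=|Q|^{2\sigma}Q .
\end{equation}
The value of $v_{\rm s}$ at $t=0$ is given by the behavior of $Q$ at infinity. The main step of the paper is that this behavior does not determine $Q$.

\begin{theorem}\label{theorem_3}
Let $\sigma\in(1,2)\cup(2,\infty)$ and $N\in\mathbb N$. There exist $A,\omega>0$ and nowhere vanishing solutions $Q_1,\dots,Q_N$ of \eqref{Q} on $\R$ such that, as $|y|\to\infty$,
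\begin{equation}\label{Qasym}
Q_m(y)=\varphi_0(y)\exp\Big(-\frac{i|\varphi_0(y)|^{2\sigma}}{b\sigma}\Big)+O(|y|^{b-1}),\qquad Q_m'(y)=O(|y|^b),
\end{equation}
and $\arg Q_m(y)-\arg Q_m(-y)\to-2\pi m$ as $y\to\infty$, for a continuous argument.
\end{theorem}

A jump of the phase by $2\pi m$ at the origin is invisible in the datum. The linear equation forgets such a jump at once. A dense defocusing gas remembers it, because the winding number can only change at a zero of $v$. The same mechanism sustains persistent currents in superconducting wires \cite{LA}.

We construct the profiles in the semiclassical limit $\omega=1/\ep\to\infty$. Each profile consists of a central \emph{plateau}, where $|Q|$ varies slowly, and two outer regions, where it oscillates rapidly and decays. There are three parameters: the mass current through the origin and the two endpoints of the plateau. To these we associate the two amplitudes at $y=\pm\infty$ and $\ep$ times the total phase difference. By averaging (see \cite{AKN} for this method), the resulting map converges to a limit as $\ep\to0$.

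We show that the limit is a local diffeomorphism when the plateau is long. The outer region is not explicit, but only its smooth dependence on the parameters and its scaling are needed. The phase difference then sweeps an interval of length $\sim1/\ep$ while both amplitudes stay fixed. Finally, a Lyapunov--Perron argument replaces $\varphi_0$, which is not in $L^2$, by any element of $\mathscr D_{A,\omega}$.

\subsection{Comparison with fluid and parabolic equations}
Non-uniqueness through self-similar solutions goes back to Haraux and Weissler \cite{HW} for the focusing heat equation. Jia and \v Sver\'ak \cite{JS} proposed to obtain it for the Navier--Stokes equations from a bifurcation or an instability of large self-similar solutions, and showed how to localize the data under spectral assumptions. Albritton, Bru\'e and Colombo \cite{ABC} realized the instability scenario with an external force. Our last step follows the localization idea of \cite{JS}, with local smoothing in place of parabolic smoothing. It needs no spectral assumption, since we only have to find one solution near each profile.

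For the NLS, self-similar solutions were studied in \cite{KW,CW98,Planchon}. For small homogeneous data they are obtained by contraction \cite{CW98,Planchon}, and are unique among small solutions. Theorem \ref{theorem_3} is a large data phenomenon.

\subsection{Organization of the paper}
Section \ref{section_pre} studies the profile equation and its limiting systems. Theorem \ref{theorem_3} is proved in Section \ref{section_3}, and Theorems \ref{theorem_1} and \ref{theorem_2} in Section \ref{section_4}.

\subsection{Notation}
\begin{itemize}
\item $\|f\|=\|f\|_{L^2(\R)}$, and $\widehat f=\F f$ is the unitary Fourier transform.
\item $\F H^s=\{f\mid (1+|x|)^sf\in L^2\}$.
\item $F'(v)$ and $F''(v)$ are derivatives over $\R$.
\item $f\lesssim g$ means $f\le Cg$, and $f\sim g$ means $f\lesssim g\lesssim f$.
\end{itemize}

\section{Preliminaries}\label{section_pre}

\subsection{The profile equation}
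Put $\omega=1/\ep$ and
\begin{equation}\label{QU}
Q(y)=\ep^{-1/(2\sigma)}e^{iy^2/4}U(\sqrt\ep\,y).
\end{equation}
Then \eqref{Q} is the case $E=1$ of
\begin{equation}\label{U}
\frac{\ep^2}2U''+\mu U+i\ep\kappa U=|U|^{2\sigma}U,\qquad \mu=E+\frac{z^2}8 .
\end{equation}
We keep the parameter $E$ for a scaling argument. Define
\[
\rho=r^2=|U|^2,\qquad J=-\ep\Im(\overline UU'),\qquad H=\frac{\ep^2}2|U'|^2+\mu\rho-\frac{\rho^{\sigma+1}}{\sigma+1}.
\]
A direct computation gives
\begin{equation}\label{JH}
J'=2\kappa\rho,\qquad H'=\frac z4\rho+2\kappa J .
\end{equation}
Where $U\ne0$, equation \eqref{U} is equivalent to the first equation in \eqref{JH} together with
\begin{equation}\label{polar}
\ep(\arg U)'=-\frac J\rho,\qquad \ep^2r''=-\partial_rW,\qquad W=\frac{J^2}{2\rho}+\mu\rho-\frac{\rho^{\sigma+1}}{\sigma+1},
\end{equation}
and we have $H=\frac12\ep^2(r')^2+W$.

The critical points of $W$ solve $\rho^\sigma+J^2/(2\rho^2)=\mu$. We call $(\mu,J)$ \emph{subsonic} if there is a root $\rho_*=r_*^2$ for which
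\[
\nu^2<c^2,\qquad\text{where}\quad \nu=J/\rho_*,\quad c=(\sigma\rho_*^\sigma)^{1/2}.
\]
This is an inequality of the form $|J|<C_\sigma\mu^{1/2+1/\sigma}$. The root $\rho_*(\mu,J)$ is the largest one. It is a nondegenerate maximum of $W$, and
\begin{equation}\label{dJ}
\partial_J\rho_*=-\frac{\nu}{c^2-\nu^2},\qquad \partial_J\nu=\frac{c^2}{\rho_*(c^2-\nu^2)} .
\end{equation}
For $J\neq0$ there is exactly one other root $\rho_\circ<\rho_*$. It is a nondegenerate minimum and satisfies $J^2/\rho_\circ^2>\sigma\rho_\circ^\sigma$.

Set $\eta=W(\rho_*)-H$. Since $dW(\rho_*)=\rho_*d\mu+\nu\,dJ$, \eqref{JH} yields
\begin{equation}\label{eta}
\eta'=(\rho_*-\rho)\Big(\frac z4-2\kappa\nu\Big).
\end{equation}
We call $\{\rho<\rho_*,\ \eta>0\}$ the \emph{well}. Note that $\eta>0$ excludes $\rho=\rho_*$. So a solution cannot leave the well as long as $(\mu,J)$ is subsonic and $z/4>2\kappa\nu$.

For frozen $\mu$ and $J>0$, the motion of $r$ in the well is periodic. For a smooth function $G(r,\mu,J)$ we write
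\[
\mathsf T[G]=\oint\frac{G\,dr}{\sqrt{2(H-W)}},\qquad \<G\>=\frac{\mathsf T[G]}{\mathsf T[1]} .
\]
The Morse lemma with parameters gives two facts.
\begin{itemize}
\item[(A1)] $\mathsf T[G]$ is smooth in $(\mu,J,H)$, up to the bottom $H=W(\rho_\circ)$. Indeed, the substitution $W=W(\rho_\circ)+x^2$ turns it into $\int_0^{2\pi}\widetilde G(\sqrt h\sin\theta,\mu,J)\,d\theta$ with $h=H-W(\rho_\circ)$. This is a smooth even function of $\sqrt h$.
\item[(A2)] As $\eta\to+0$, $\mathsf T[G]$ and all its derivatives in $(\mu,J)$ at fixed $\eta$ are $O(|\log\eta|)$, locally uniformly. Indeed, with $W=W(\rho_*)-x^2$, a neighborhood of $\rho_*$ contributes $\int_{\sqrt\eta}^\infty\widetilde G(x,\mu,J)(x^2-\eta)^{-1/2}dx$, where $\widetilde G$ is smooth with compact support in $x$. The rest is smooth up to $\eta=0$.
\end{itemize}
The \emph{averaged system} is
\begin{equation}\label{av}
J'=2\kappa\<\rho\>,\qquad H'=\frac z4\<\rho\>+2\kappa J .
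\end{equation}
Its solutions satisfy \eqref{eta} with $\<\rho\>$ in place of $\rho$. It is invariant under
\begin{equation}\label{scale}
(z,E,\rho,J,H)\mapsto(\lambda z,\lambda^2E,\lambda^{2/\sigma}\rho,\lambda^{1+2/\sigma}J,\lambda^{2+2/\sigma}H),\qquad\lambda>0 .
\end{equation}

\subsection{Behavior at infinity}
Let $k=\sqrt{2\mu}$ and $P_\pm=H/k\pm J$.

\begin{lemma}\label{lemma_tail}
There are $\delta_0,Y_0>0$ with the following property. Let $|E|\le1$, $0<\ep\le1$ and $Y\ge Y_0$, and let $U$ solve \eqref{U} with
\begin{equation}\label{small}
J>0,\qquad\rho^\sigma\le\mu,\qquad H<\delta_0Y^{2+2/\sigma}\qquad\text{at }z=Y .
\end{equation}
Then $U$ extends to $[Y,\infty)$ without zeros, and there are $A>0$ and $\psi\in\R$ such that
\begin{gather}
z^{-4\kappa}P_+=A^2+O(z^{-2}),\qquad P_-=O(z^{-4\kappa}),\label{tail1}\\
\int_Y^z\frac J\rho=\frac{z^2}4+2E\log z+\psi+\frac{A^{2\sigma}}{b\sigma}z^{-2b\sigma}+O(z^{-4\kappa}),\label{tail2}\\
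|U|=Az^{-b}+O(z^{b-1}),\qquad \ep U'+\tfrac i2zU=O(z^b).\label{tail3}
\end{gather}
The constants depend on $Y$ and on a positive lower bound for $H(Y)$, but not on $\ep$. The estimates \eqref{tail1} also hold for solutions of \eqref{av} which satisfy \eqref{small}.
\end{lemma}

\begin{proof}
Since $J$ increases, $U$ has no zeros. As long as $\rho^\sigma\le\mu$, we have $H\ge\frac12\ep^2|U'|^2+\frac\sigma{\sigma+1}\mu\rho$, and hence
\[
P_+\sim H/z,\qquad z\rho+|P_-|+\ep|\rho'|\lesssim P_+ .
\]
From \eqref{JH} and \eqref{U} we obtain
\begin{equation}\label{Ppm}
P_\pm'=\pm\frac{2\kappa}kP_\pm+(k'\pm2\kappa)\Big(\rho-\frac H{k^2}\Big),\qquad
k^2\rho-H=\frac{\sigma+2}{\sigma+1}\rho^{\sigma+1}-\frac{\ep^2}4\rho''.
\end{equation}
Therefore $\widetilde P_\pm=P_\pm+\ep^2(k'\pm2\kappa)\rho'/(4k^2)=P_\pm+O(z^{-2}P_+)$ satisfy
\[
\widetilde P_\pm'=\pm\frac{4\kappa}z\widetilde P_\pm+O\big((1+\rho^\sigma)z^{-3}P_+\big).
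\]
Suppose that $\rho^\sigma\le\delta_0^{1/2}z^2$ on $[Y,z_1]$. Since $4\kappa<1$, the function $\widetilde P_+/z$ decreases there if $\delta_0$ and $1/Y_0$ are small. This gives $\rho^\sigma\lesssim\delta_0^\sigma Y^2$, which improves the assumption. So $U$ is global and $\rho$ is bounded. It follows that $(\log(z^{-4\kappa}\widetilde P_+))'=O(z^{-3})$, and then that $(z^{4\kappa}\widetilde P_-)'=O(z^{8\kappa-3})$. As $8\kappa<2$, this proves \eqref{tail1}. For \eqref{av}, the identities \eqref{Ppm} hold in averaged form without the term $\rho''$, and the proof is the same.

Next let $\alpha=\frac12(U+i\ep U'/k)$ and $\beta=U-\alpha$. Then $|\alpha|^2-|\beta|^2=J/k>0$, and
\[
|\alpha|^2=\frac{P_+}{2k}+O(z^{-2}\rho^{\sigma+1}),\qquad|\beta|^2=\frac{P_-}{2k}+O(z^{-2}\rho^{\sigma+1}).
\]
Since $4\kappa=1-2b$, we get $|\alpha|=Az^{-b}(1+O(z^{-2}))$ and $\beta=O(z^{b-1})$. Together with $\ep U'=-ik(\alpha-\beta)$, this gives \eqref{tail3}. Finally,
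\[
\ep\alpha'=-ik\alpha+\frac ik\rho^\sigma U+\frac{\ep\kappa}kU-\frac{\ep k'}{2k}(\alpha-\beta),
\]
so that
\[
\ep(\arg\alpha)'=-k+\frac{|\alpha|^{2\sigma}}k+O\Big(\frac{|\beta|}{z|\alpha|}\Big)
=-\frac z2-\frac{2E}z+2A^{2\sigma}z^{-1-2b\sigma}+O(z^{-1-4\kappa}).
\]
As $|\beta|<|\alpha|$, we have $\arg U-\arg\alpha=O(|\beta/\alpha|)$. Now \eqref{tail2} follows from \eqref{polar}.
\end{proof}

\subsection{The plateau}
On the plateau, $\rho$ stays at the maximum $\rho_*$ of $W$. So we consider
\begin{equation}\label{plateau}
\bar J'=2\kappa\rho_*(\mu,\bar J).
\end{equation}
For $E=0$ it has the solution $J_0=\xi_0z^{1+2/\sigma}$, $z>0$, for which
\begin{equation}\label{power}
\nu=\nu_0z,\qquad\rho_*^\sigma=\Big(\frac18-\frac{\nu_0^2}2\Big)z^2,\qquad \nu_0=\frac{2\kappa\sigma}{\sigma+2}.
\end{equation}
It is subsonic because $16\kappa^2\sigma<\sigma+2$. For $E=1$, let $\bar J(z,j)$ be the solution with $\bar J(0,j)=j$. Note that $\bar J(-z,j)=-\bar J(z,-j)$.

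\begin{lemma}\label{lemma_plateau}
The solution $\bar J(\cdot,0)$ is global and subsonic, and $z/4>2\kappa\nu$ for $z>0$. Moreover, $z^{-1-2/\sigma}\bar J(z,0)=\xi_0+O(1/z)$ as $z\to\infty$.
\end{lemma}

\begin{proof}
Differentiating $\rho_*^\sigma+\nu^2/2=\mu$ and $\rho_*\nu=\bar J$, we find
\begin{equation}\label{ell}
\ell:=\frac{\rho_*'}{\rho_*}=\frac{z/4-2\kappa\nu}{c^2-\nu^2},\qquad\nu'=2\kappa-\nu\ell .
\end{equation}
Since $4\kappa^2<1/4$, we have $\ell>0$ for small $z>0$. As long as $\ell>0$, we have $0<\nu<2\kappa z$, so the numerator of $\ell$ exceeds $(1/4-4\kappa^2)z$. Hence $\ell>0$ as long as the solution is subsonic.

The ratio $M=\nu/c$ satisfies $M'=2\kappa/c-(1+\sigma/2)M\ell$. On a compact subinterval of $(0,\infty)$ we have $c\sim1$ and $\ell\gtrsim(1-M^2)^{-1}$. So $M'<0$ when $M$ is close to $1$, and $M$ never reaches $1$.

Finally, $\rho_*$ is decreasing in $J>0$, and $\rho_*(1+z^2/8,J_0)-\rho_*(z^2/8,J_0)=O(z^{2/\sigma-2})$ for $z\ge1$. Thus $|\bar J-J_0|'\lesssim z^{2/\sigma-2}$, which gives $|\bar J-J_0|\lesssim z^{2/\sigma}$.
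\end{proof}

\subsection{The outer region}
We now leave the plateau and enter the well.

\begin{lemma}\label{lemma_outer}
For $(E,\xi)$ near $(0,\xi_0)$, the system \eqref{av} has a unique solution on $[1,\infty)$ with $J(1)=\xi$, $\eta(1)=0$ and $\eta>0$ on $(1,\infty)$. It satisfies \eqref{small} for large $Y$. The limits
\[
\mathsf a(E,\xi)=\frac12\lim_{z\to\infty}\log(z^{-4\kappa}P_+),\qquad
\mathsf p(E,\xi)=\lim_{z\to\infty}\Big(\int_1^z\<J/\rho\>-\frac{z^2}4-2E\log z\Big)
\]
exist and are smooth functions of $(E,\xi)$.
\end{lemma}

\begin{proof}
\emph{Step 1: near $z=1$.} Here $z/4-2\kappa\nu$ is bounded from below, because $2\kappa\nu_0<1/4$. By \eqref{eta} we can use $\eta$ as the independent variable. With $\psi=\int_1^z\<J/\rho\>$, the system becomes
\[
\frac d{d\eta}(z,J,\psi)=\frac{\big(\mathsf T[1],\,2\kappa\mathsf T[\rho],\,\mathsf T[J/\rho]\big)}{\mathsf T[\rho_*-\rho]\,(z/4-2\kappa\nu)} .
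\]
The denominator is bounded from below for small $\eta$. By (A2), each derivative of the right-hand side in $(z,J,E)$ is bounded by a power of $|\log\eta|$, which is integrable. Hence there is a unique solution for $0\le\eta\le\eta_1$, with $\eta_1$ small, and its value at $\eta_1$ is smooth in $(E,\xi)$.

\emph{Step 2: the solution with $(E,\xi)=(0,\xi_0)$.} Since $\<\rho\><\rho_*$, comparison with \eqref{plateau} gives $J\le J_0$. Thus $(\mu,J)$ stays subsonic, $\nu\le\nu_0z$, and $\eta$ increases. The bottom of the well is not reached, because it is invariant:
\[
(H-W(\rho_\circ))'=(\<\rho\>-\rho_\circ)(z/4-2\kappa J/\rho_\circ).
\]
So the solution is global.

The action $I=\oint\sqrt{2(H-W)}\,dr$ satisfies $dI=\mathsf T[1](dH-\<\rho\>d\mu-\<J/\rho\>dJ)$. By the Cauchy--Schwarz inequality,
\[
I'=2\kappa J\,\mathsf T[1]\big(1-\<\rho\>\<1/\rho\>\big)\le0 .
\]
Use \eqref{scale} to pass to the orbit with $\mu=1/8$ and parameters
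\[
\widehat J=z^{-1-2/\sigma}J\in(0,\xi_0],\qquad\widehat H=z^{-2-2/\sigma}H .
\]
Its action $z^{-1-2/\sigma}I$ tends to zero. Fix $\delta>0$. At large $z$ where $\widehat J\ge\delta$, we therefore have $\<\rho\>=(1+o(1))\rho_\circ$. The inequality $J^2/\rho_\circ^2>\sigma\rho_\circ^\sigma$ gives $J/\rho_\circ\ge\frac z2(1+2/\sigma)^{-1/2}$. Hence, at such points,
\[
\frac{zJ'}J\le4\kappa\Big(1+\frac2\sigma\Big)^{1/2}+o(1).
\]
The constant on the right is less than $1+2/\sigma$, so $\widehat J$ decreases there at a fixed rate in $\log z$. Consequently $\widehat J\to0$. If $\widehat J$ is small and $\widehat H\ge\delta$, the action of the orbit is bounded from below. So $\widehat H\to0$ as well, and \eqref{small} holds for large $Y$.

By \eqref{tail1}, we can fix $Y$ so that $P_-/P_+$ and $P_+^\sigma k^{-\sigma-2}$ are as small as we wish on $[Y,\infty)$. By Step 1 and (A1), the solutions with nearby $(E,\xi)$ exist up to $Y$ and depend smoothly on $(E,\xi)$. They satisfy \eqref{small}, and hence \eqref{tail1}.

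\emph{Step 3: $z\ge Y$.} Put $p=\log(z^{-4\kappa}P_+)$, $q=P_-/P_+$ and $g=P_+^\sigma k^{-\sigma-2}$. The substitution $\rho=(P_+/k)\tilde\rho$ transforms the frozen orbit into the orbit of energy $(1+q)/2$ for the potential
\[
\frac{(1-q)^2}{8\tilde\rho}+\frac{\tilde\rho}2-\frac{g\tilde\rho^{\sigma+1}}{\sigma+1}.
\]
As in (A1), $\<\tilde\rho^{\sigma+1}\>$ and $k^{-1}\<J/\rho\>=\<(1-q)/(2\tilde\rho)\>$ are smooth in $(g,q)$ near $0$, up to the bottom of the well. The latter equals $1$ at $g=0$, since it is then the mean angular velocity of a planar harmonic oscillator of frequency one.

We have $g=e^{\sigma p}z^{4\kappa\sigma}k^{-\sigma-2}=O(z^{-2-2b\sigma})$. So the averaged form of \eqref{Ppm} gives
\[
p'=G_1,\qquad q'=-\frac{8\kappa}zq+G_2,\qquad\<J/\rho\>=\frac z2+\frac{2E}z+G_3 .
\]
Here $G_1,G_2=O(z^{-3})$ and $G_3=O(z^{-1-2b\sigma})$ are functions of $(z,p,q,E)$, and the same bounds hold for all their derivatives in $(p,q,E)$. By Gronwall's inequality, all derivatives of $(p,q)$ with respect to $(E,\xi)$ are bounded on $[Y,\infty)$. Thus $\int_Y^\infty G_1$ and $\int_Y^\infty G_3$ are smooth in $(E,\xi)$.
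\end{proof}

\subsection{The limiting data map}
Let $E=1$, let $Z$ be large and $|j|$ small. We follow $\bar J(\cdot,j)$ on $[0,Z]$. At $z=Z$ we switch to the solution of \eqref{av} which starts from $\eta=0$. By Lemmas \ref{lemma_plateau} and \ref{lemma_outer} and the scaling \eqref{scale}, the logarithm of the amplitude at infinity and the renormalized phase are
\begin{align*}
\mathcal A(j,Z)&=\Big(b+\frac1\sigma\Big)\log Z+\mathsf a(Z^{-2},\xi),\\
\Theta(j,Z)&=\int_0^Z\nu\,dz+Z^2\mathsf p(Z^{-2},\xi)-2\log Z,
\end{align*}
where $\xi=Z^{-1-2/\sigma}\bar J(Z,j)$. Reflection in $z$ changes the sign of $j$. For a plateau $[-Z_-,Z_+]$ we are thus led to the map
\[
\Phi(j,Z_+,Z_-)=\big(\mathcal A(j,Z_+),\ \mathcal A(-j,Z_-),\ \Theta(j,Z_+)-\Theta(-j,Z_-)\big).
\]

\begin{proposition}\label{prop_nondeg}
If $Z$ is large enough, then $\Phi$ is a local diffeomorphism at $(0,Z,Z)$.
\end{proposition}

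\begin{proof}
All quantities are evaluated at $j=0$. The Jacobian matrix is invertible provided that $\partial_Z\mathcal A\ne0$ and
\[
D(Z):=\partial_j\Theta-\partial_Z\Theta\,\frac{\partial_j\mathcal A}{\partial_Z\mathcal A}\ne0 .
\]
By Lemma \ref{lemma_plateau} and \eqref{plateau}, each of $\xi-\xi_0$, $Z\partial_Z\xi$ and $\nu(Z)/Z-\nu_0$ is $O(1/Z)$. Hence
\[
Z\partial_Z\mathcal A=b+\frac1\sigma+O(1/Z),\qquad Z^{-1}\partial_Z\Theta=\nu_0+2\mathsf p(0,\xi_0)+O(1/Z).
\]
In particular $\partial_Z\mathcal A\neq0$ for large $Z$. The function $K=\partial_j\bar J$ solves
\begin{equation}\label{K}
K'=-\frac{2\kappa\nu}{c^2-\nu^2}K,\qquad K(0)=1,
\end{equation}
so that $0<K\le1$ for $z\ge0$. Since $\partial_j\xi=Z^{-1-2/\sigma}K(Z)$, it follows from \eqref{dJ} that
\begin{equation}\label{D}
D(Z)=\int_0^Z\frac{c^2K}{\rho_*(c^2-\nu^2)}\,dz+C_0Z^{1-2/\sigma}K(Z)+O(Z^{-2/\sigma}),
\end{equation}
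where $C_0$ does not depend on $Z$.

If $\sigma<2$, the last two terms tend to zero and the integrand is positive. This completes the proof in that case.

If $\sigma>2$, the first two terms are of the same order and we need an exact formula. Now $b=1/\sigma$. Put
\[
n=-2\kappa=\frac1\sigma-\frac12\in\Big(-\frac12,0\Big),\qquad V=\frac z2-\nu,\qquad\zeta=\frac{\sigma V}{2c}.
\]
By \eqref{ell}, we have $\sigma\ell=(\nu+\sigma V/2)/(c^2-\nu^2)$, $V'=1/\sigma+\nu\ell$ and $c'=\sigma c\ell/2$. Therefore
\[
\zeta'=\frac1{2c}\Big(1+\Big(\nu-\frac{\sigma V}2\Big)\sigma\ell\Big)=\frac{c(1-\zeta^2)}{2(c^2-\nu^2)} .
\]
As $\zeta(0)=0$, we have $0\le\zeta<1$. In \eqref{power} we now have $V=2z/(\sigma+2)$ and $c=\sigma z/(\sigma+2)$, so $\zeta\to1$ by Lemma \ref{lemma_plateau}. Moreover,
\[
\Big(\log\Big(\frac{\rho_*}c(1-\zeta^2)^n\Big)\Big)'=n\sigma\ell-\frac{nc\zeta}{c^2-\nu^2}=\frac{n\nu}{c^2-\nu^2}.
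\]
Comparing with \eqref{K}, we get $K=\sqrt\sigma\,(\rho_*/c)(1-\zeta^2)^n$.

The integrand in \eqref{D} is thus $2\sqrt\sigma(1-\zeta^2)^{n-1}\zeta'$. Also, $Z^{1-2/\sigma}\rho_*/c$ equals a positive constant up to $O(1/Z)$. In particular $(1-\zeta(Z)^2)^n\lesssim Z^{1-2/\sigma}$, because $K\le1$. We use the identity
\[
2n\int_0^\zeta(1-x^2)^{n-1}dx=(2n+1)\int_0^\zeta(1-x^2)^ndx-\zeta(1-\zeta^2)^n
\]
and conclude that, for some constant $C_1$,
\[
D(Z)=C_1\big(1-\zeta(Z)^2\big)^n+\sqrt\sigma\,\frac{2n+1}n\int_0^1(1-x^2)^ndx+o(1).
\]
If $C_1\ne0$, then $|D(Z)|\to\infty$. If $C_1=0$, then $D(Z)$ has a nonzero limit, since $2n+1=2/\sigma$.
\end{proof}

\section{Proof of Theorem \ref{theorem_3}}\label{section_3}

In this section $E=1$. Fix $Z$ as in Proposition \ref{prop_nondeg}. Fix $Y>2Z$ such that the solution of \eqref{av} which leaves $\bar J(\cdot,0)$ at $z=Z$ satisfies \eqref{small}. Let $\mathcal B$ be a closed ball of parameters $(j,Z_+,Z_-)$ centered at $(0,Z,Z)$. We take it so small that:
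\begin{itemize}
\item $\Phi$ is a diffeomorphism on a neighborhood of $\mathcal B$;
\item the corresponding solutions of \eqref{av} satisfy \eqref{small} at $Y$;
\item $\bar J(\cdot,\pm j)$ is subsonic on $[-Y,Y]$, and satisfies $\bar J>0$ and $z/4>2\kappa\nu$ on $[Z/2,Y]$.
\end{itemize}
All estimates below are uniform on $\mathcal B$. We write $\bar r=r_*(\mu,\bar J)$ and $\bar\nu=\bar J/\bar r^2$.

\begin{lemma}\label{lemma_inner}
For small $\ep$ and $(j,Z_+,Z_-)\in\mathcal B$, equation \eqref{U} has a solution without zeros on $[-Z_-,Z_+]$, such that $U(0)>0$ and $(U(0),U'(0))$ is continuous on $\mathcal B$. It satisfies
\[
\sup|J-\bar J|+\int_{-Z_-}^{Z_+}\Big|\frac J\rho-\bar\nu\Big|\,dz\lesssim\ep .
\]
At both endpoints, $\rho<\rho_*$ and $\eta\sim\ep$.
\end{lemma}

\begin{proof}
Let $\Gamma(z,r,J)=-\partial_rW$. Then $\Gamma(z,\bar r,\bar J)=0$. There are $\delta,c_0>0$ such that $\partial_r\Gamma\ge2c_0$ for $|r-\bar r|\le3\delta$ and $|J-\bar J|\le\delta$. Outside this region we modify $\Gamma$ and the function $r\mapsto r^2$, so that both are globally Lipschitz in $(r,J)$ and $\partial_r\Gamma\ge2c_0$ everywhere.

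For a continuous function $J$, let $r[J]$ be the unique solution of the monotone boundary value problem
\[
\ep^2r''=\Gamma(z,r,J),\qquad r=\bar r-\delta\quad\text{at }z=-Z_-,\,Z_+ .
\]
Let $\|f\|_L=\sup|f|/\cosh(Lz)$. If $\ep^2L^2\le c_0$, the maximum principle gives
\[
\|r[J]-r[\tilde J]\|_L\le C\|J-\tilde J\|_L
\]
with $C$ independent of $L$. So, for a large fixed $L$, the map $J\mapsto j+2\kappa\int_0^zr[J]^2$ is a contraction. Let $J$ be its fixed point and $r=r[J]$. By uniqueness and compactness, $(r(0),r'(0))$ is continuous on $\mathcal B$.

Let $d(z)$ be the distance to the endpoints. The maximum principle also gives
\[
-C\ep^2-\delta\big(e^{-\sqrt{c_0}(Z_+-z)/\ep}+e^{-\sqrt{c_0}(Z_-+z)/\ep}\big)\le r[\bar J]-\bar r\le C\ep^2 .
\]
Thus $\bar J$ is a fixed point up to an error $O(\ep)$. It follows that
\begin{equation}\label{layer}
J-\bar J=O(\ep),\qquad -C\ep-2\delta e^{-\sqrt{c_0}\,d/\ep}\le r-\bar r\le C\ep .
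\end{equation}
In particular the modifications are not seen. By \eqref{polar}, $U=r\exp(-\frac i\ep\int_0^zJ/r^2)$ solves \eqref{U}, and the stated estimate follows from \eqref{layer}.

It remains to estimate $\eta$, say at $Z_+$. Near $z_1=Z_+-\sqrt\ep$ we have $r-\bar r=O(\ep)$ and $\ep^2r''=O(\ep)$. By interpolation $\ep r'=O(\ep)$ there, and hence $\eta(z_1)=O(\ep^2)$. We integrate \eqref{eta} over $[z_1,Z_+]$. By \eqref{layer}, the negative part of $\rho_*-\rho$ contributes $O(\ep^{3/2})$, and the positive part contributes $O(\ep)$. On the other hand $\ep r'=O(1)$, so $r_*-r\ge\delta/2$ on an interval of length $\gtrsim\ep$ ending at $Z_+$. Hence $\eta(Z_+)\sim\ep$.
\end{proof}

\begin{lemma}\label{lemma_conv}
For small $\ep$, the solutions in Lemma \ref{lemma_inner} extend to $\R$ without zeros. They satisfy the conclusions of Lemma \ref{lemma_tail} at both ends, with amplitudes $A_\pm$. If
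\[
\vartheta_\pm=\lim_{z\to\pm\infty}\Big(\int_0^z\frac J\rho-\frac{z^2}4-2\log|z|\Big),
\]
then $\Phi_\ep=(\log A_+,\log A_-,\vartheta_+-\vartheta_-)$ is continuous on $\mathcal B$, and $\Phi_\ep\to\Phi$ uniformly as $\ep\to0$.
\end{lemma}

\begin{proof}
By reflection, it suffices to consider $z>0$. While the solution is in the well, we have $J'\le2\kappa\rho_*(\mu,J)$, and so $J(Z_+)\le J\le\bar J+O(\ep)$. Hence $(\mu,J)$ stays in a compact subsonic set, and $z/4-2\kappa\nu\gtrsim1$. By \eqref{eta}, the solution remains in the well on $[Z_+,Y]$ and $\eta$ increases. In particular $\rho\sim1$ and $\ep r'=O(1)$, and $J$ and $H$ are uniformly Lipschitz.

Take any sequence $\ep\to0$ and any convergent sequence of parameters. Along a subsequence, $(J,H,\eta)$ converges uniformly to some $(J_\infty,H_\infty,\eta_\infty)$, with $\eta_\infty(Z_+)=0$.

We claim that $\eta_\infty>0$ on $(Z_+,Y]$. Let $x=r_*(\mu,J)-r$. Since $\eta\le W(\rho_*)-W(\rho)\lesssim x^2$, we have $x\gtrsim\sqrt\eta\gtrsim\sqrt\ep$. By \eqref{JH}, $\ep^2r_*''=O(\ep)$. Hence there are $\delta_1,c_1>0$ such that
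\[
\ep^2x''\ge c_1^2x\qquad\text{whenever }x\le\delta_1 .
\]
If $x\le\delta_1$ on an interval of length $2l$, then $x\le\delta_1/\cosh(c_1l/\ep)$ at its midpoint. So every interval $[z,z+C\ep\log(C/\eta(z))]$ contains a point where $x\ge\delta_1$. Around that point, $\eta$ increases by an amount $\gtrsim\ep$.

After $m$ such steps from $Z_+$, we have $\eta\gtrsim m\ep$, and the distance covered is at most
\[
C\ep\sum_{i=1}^m\log\frac C{i\ep}\lesssim m\ep\log\frac C{m\ep}.
\]
Taking $m\ep$ close to an arbitrarily small fixed number proves the claim.

Now let $z_1\in(Z_+,Y)$ and $z_\ep\to z_1$. By \eqref{polar}, $\tau\mapsto r(z_\ep+\ep\tau)$ converges locally uniformly, along subsequences, to a solution of the frozen equation with parameters $(\mu,J_\infty,H_\infty)(z_1)$. This solution is periodic or constant, since $\eta_\infty(z_1)>0$. So the averages of $\rho$ and $J/\rho$ over $[z_\ep,z_\ep+S\ep]$ are equal to $\<\rho\>$ and $\<J/\rho\>$, up to an error $O(1/S)+o(1)$, locally uniformly in $z_1$.

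It follows that $\rho\rightharpoonup\<\rho\>$ and $J/\rho\rightharpoonup\<J/\rho\>$ weakly. Thus $(J_\infty,H_\infty)$ solves \eqref{av}. By the uniqueness in Lemma \ref{lemma_outer}, it is the solution used in the definition of $\mathcal A$ and $\Theta$.

In particular, \eqref{small} holds for small $\ep$, uniformly on $\mathcal B$, and Lemma \ref{lemma_tail} applies. By \eqref{tail1}, the solution stays deep inside the well for $z\ge Y$ up to any fixed $Y'$, since there $\rho^\sigma\lesssim\delta_0^\sigma Y^2$. So the preceding averaging argument is valid on every bounded interval. The remainders in \eqref{tail1} and \eqref{tail2} are uniform in $\ep$ and on $\mathcal B$. Therefore $\log A_+$ and $\vartheta_+$ are continuous on $\mathcal B$, and they converge to $\mathcal A(j,Z_+)$ and $\Theta(j,Z_+)$ along our sequence. As the sequence was arbitrary, the convergence is uniform.
\end{proof}

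\begin{proof}[Proof of Theorem \ref{theorem_3}]
Write $\Phi(0,Z,Z)=(\log A_0,\log A_0,0)$. By Lemma \ref{lemma_conv} and the stability of the Brouwer degree, $\Phi_\ep(\mathcal B)$ contains a fixed ball around this point for all small $\ep$. Fix $\ep$ so small that this ball contains
\[
(\log A_0,\log A_0,2\pi\ep m),\qquad m=1,\dots,N .
\]
Let $U_m$ be corresponding solutions, each multiplied by the constant $e^{i(\vartheta_++\log\ep)/\ep}$. Since $\vartheta_+-\vartheta_-\in2\pi\ep\mathbb Z$, \eqref{tail2} and \eqref{tail3} show that, at both ends,
\[
U_m(z)=A_0|z|^{-b}\exp\Big(-\frac i\ep\Big(\frac{z^2}4+\log\frac{z^2}\ep+\frac{A_0^{2\sigma}}{b\sigma}|z|^{-2b\sigma}\Big)\Big)+O(|z|^{b-1}).
\]
Define $Q_m$ by \eqref{QU}. Then \eqref{Qasym} holds with $\omega=1/\ep$ and $A=\ep^{-1/(2\sigma)-b/2}A_0$; the bound on $Q_m'$ is the second part of \eqref{tail3}. Finally, $\arg Q_m(y)-\arg Q_m(-y)$ tends to $-(\vartheta_+-\vartheta_-)/\ep=-2\pi m$.
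\end{proof}

\section{Proofs of Theorems \ref{theorem_1} and \ref{theorem_2}}\label{section_4}

Let $A$ and $\omega$ be as in Theorem \ref{theorem_3}, and let $\varphi\in\mathscr D_{A,\omega}$. Let $Q$ be one of the profiles $Q_m$, and define $v_{\rm s}$ by \eqref{ss}. Equation \eqref{v} and its solution $v_{\rm s}$ are invariant under
\[
\mathcal S_\lambda v(t,x)=\lambda^{b/2+i\omega}v(\lambda t,\sqrt\lambda\,x),\qquad\lambda>0 .
\]
By \eqref{Qasym},
\begin{equation}\label{vs}
|v_{\rm s}|\lesssim(\sqrt t+|x|)^{-b},\qquad|\partial_xv_{\rm s}|\lesssim t^{2\kappa-1}(\sqrt t+|x|)^b .
\end{equation}
We look for a solution of \eqref{v} of the form $v=v_{\rm s}+h+w$, where $h$ corrects the datum. Put
\[
\mathcal E=(i\partial_t-H_0)(v_{\rm s}+h)-t^{-a}F(v_{\rm s}+h),\qquad h_\lambda=\mathcal S_\lambda h,\qquad\mathcal E_\lambda=\lambda\mathcal S_\lambda\mathcal E .
\]

\emph{The case $1<\sigma<2$.} We take $X=L^2(\R)$, $\gamma_0=-\kappa$ and $\gamma_1=\kappa$. Let $\chi\in C_c^\infty(\R)$ be equal to $1$ near the origin, with $\varphi=\varphi_0$ on its support. Set
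\[
v_{\rm o}=\varphi\exp\Big(-\frac{i|\varphi|^{2\sigma}t^{b\sigma}}{b\sigma}\Big),\qquad h=(1-\chi)(v_{\rm o}-v_{\rm s}).
\]
We have $i\partial_tv_{\rm o}=t^{-a}F(v_{\rm o})$, and $v_{\rm o}$ is bounded in $C^2$ away from $x=0$. Where $\chi(1-\chi)\ne0$, \eqref{Qasym} and \eqref{vs} give $v_{\rm s}-v_{\rm o}=O(t^{2\kappa})$ and $\partial_x(v_{\rm s}-v_{\rm o})=O(t^{2\kappa-1})$. As $a<1$, we obtain $\|\mathcal E(t)\|\lesssim t^{2\kappa-1}$ for $t\le1$.

\emph{The case $\sigma>2$.} We take $X=\{f\in H^1\mid|x|^{1/2}f\in L^2\}$, $\gamma_0=1/2-\kappa$ and $\gamma_1=1/2$. Set $h=\varphi-\varphi_0$. Then
\[
\mathcal E=\tfrac12h''+F(v_{\rm s})-F(v_{\rm s}+h)
\]
vanishes near $x=0$. Since $2b\sigma=2$, \eqref{vs} gives $\|(1+|x|)^{1/2}\mathcal E\|\lesssim1$ and $\|\partial_x\mathcal E\|\lesssim t^{2\kappa-1}$.

Under $\mathcal S_\lambda$, the norms $\|f\|$, $\|\partial_xf\|$ and $\||x|^{1/2}f\|$ are multiplied by $\lambda^{-\kappa}$, $\lambda^{1/2-\kappa}$ and $\lambda^{-1/4-\kappa}$, respectively. Hence in both cases, for $1\le t\le2$ and small $\lambda$,
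\begin{equation}\label{err}
\|\mathcal E_\lambda(t)\|_X\lesssim\lambda^{\gamma_1},\qquad|h_\lambda|\lesssim\min\{\lambda^{b/2},(1+|x|)^{-b}\}.
\end{equation}
Let $S=C([1,2];X)\cap L^4([1,2];L^\infty)$.

\begin{proposition}\label{prop_local}
There are $\gamma\in(\max\{\gamma_0,0\},\gamma_1)$, an integer $n_0$ and a function $w$ on $(0,2^{-n_0}]\times\R$, such that $v=v_{\rm s}+h+w$ solves \eqref{v} and
\begin{equation}\label{wbound}
\|\mathcal S_{2^{-n}}w\|_S\lesssim2^{-\gamma n},\qquad n>n_0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: one dyadic interval.} The function $\mathcal S_\lambda w$, which we denote by $w$ in this step, has to solve
\begin{equation}\label{w}
(i\partial_t-H_0)w-t^{-a}F'(v_{\rm s})w=t^{-a}\mathcal N_\lambda(w)-\mathcal E_\lambda,\qquad1\le t\le2,
\end{equation}
where $\mathcal N_\lambda(w)=F(v_{\rm s}+h_\lambda+w)-F(v_{\rm s}+h_\lambda)-F'(v_{\rm s})w$.

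The potential $F'(v_{\rm s})$ is bounded and tends to zero as $|x|\to\infty$. If $\sigma>2$, the same is true of its derivative in $x$, which is $O((1+|x|)^{2b-2})$. By the Strichartz and Gronwall inequalities, the linear equation with this potential and a source term $G$ satisfies
\begin{equation}\label{lin}
\|w\|_S\lesssim\|w(1)\|_X+\|G\|_{L^1([1,2];X)} .
\end{equation}

We claim that, for $w_1,w_2$ in the unit ball of $S$,
\begin{equation}\label{Lip}
\|\mathcal N_\lambda(w_1)-\mathcal N_\lambda(w_2)\|_{L^1X}\lesssim(\lambda^{b/2}+\|w_1\|_S+\|w_2\|_S)\|w_1-w_2\|_S .
\end{equation}
The difference is an average of the terms $B(w_1-w_2)$, where $B=F'(v_{\rm s}+h_\lambda+w)-F'(v_{\rm s})$ and $w$ lies on the segment from $w_1$ to $w_2$. We have $|B|\lesssim|h_\lambda|+|w|+|w|^{2\sigma}$. If $\sigma<2$, this suffices, by the $L^4L^\infty$ norm.

If $\sigma>2$, we also have to bound $\partial_xB$ in $L^2+L^\infty$. The term $F''(v_{\rm s}+h_\lambda+w)\partial_x(h_\lambda+w)$ is bounded as required, since $|\partial_xh_\lambda|\lesssim\lambda^{b/2}$. By \eqref{vs} and \eqref{err}, the remaining term satisfies
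\[
\big|\big(F''(v_{\rm s}+h_\lambda+w)-F''(v_{\rm s})\big)\partial_xv_{\rm s}\big|\lesssim|h_\lambda|+|w|(1+|x|)^b .
\]
Since $b<1/2$, the claim follows.

By \eqref{err}, \eqref{lin} and \eqref{Lip}, for $\lambda=2^{-n}$ with $n$ large and for small $f\in X$, equation \eqref{w} has a unique small solution $w\in S$ with $w(1)=f$. It satisfies $\|w\|_S\lesssim\|f\|_X+2^{-\gamma_1n}$. Write
\[
(\mathcal S_2w)(1)=Tf+R_n(f),
\]
where $T$ is the corresponding real-linear operator for \eqref{w} with zero right-hand side. Then $\|R_n(0)\|_X\lesssim2^{-\gamma_1n}$. The Lipschitz constant of $R_n$ on the ball of radius $\delta$ tends to zero as $\delta\to0$ and $n\to\infty$.

\emph{Step 2: the spectrum of $T$.} Let $T_0$ be the analogue of $T$ without the potential, so that
\[
T_0^mf=\big(\mathcal S_{2^m}[e^{-i(t-1)H_0}f]\big)(1).
\]
The free flow conserves $\|f\|$ and $\|\partial_xf\|$, and $\||x|^{1/2}e^{-i(t-1)H_0}f\|^2\lesssim t\|f\|_X^2$ when $\sigma>2$. Hence $\|T_0^m\|_{X\to X}\lesssim2^{\gamma_0m}$.

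The operator $T-T_0$ is compact. Indeed, by \eqref{lin},
\[
\|(T-T_0)f\|_X\lesssim\|F'(v_{\rm s})e^{-i(t-1)H_0}f\|_{L^1([1,2];X)} .
\]
If $f_i\rightharpoonup0$ in $L^2$, then $e^{-itH_0}f_i\to0$ in $L^2_{\rm loc}(\R^2)$. This follows from the gain of half a derivative in the local smoothing estimate \cite{CS} and the Aubin--Lions lemma. We apply this fact to $f_i$, and also to $\partial_xf_i$ when $\sigma>2$. Since the potential decays at infinity, $f_i\rightharpoonup0$ in $X$ implies $(T-T_0)f_i\to0$.

By the analytic Fredholm theorem, the spectrum of the complexification of $T$ is discrete outside the disk of radius $2^{\gamma_0}$. Choose $\gamma\in(\max\{\gamma_0,0\},\gamma_1)$ so that the circle of radius $2^\gamma$ does not meet it. Let $\Pi_-$ and $\Pi_+$ be the Riesz projections for the inside and the outside of this circle. They are real, and for some $\delta>0$,
\[
\|T^m\Pi_-\|\lesssim2^{(\gamma-\delta)m},\qquad\|T^{-m}\Pi_+\|\lesssim2^{-(\gamma+\delta)m},\qquad m\ge0 .
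\]

\emph{Step 3: gluing.} The solutions on the intervals $[2^{-n},2^{1-n}]$ fit together if their rescaled initial values $f_n$ satisfy $f_{n-1}=Tf_n+R_n(f_n)$ for $n>n_0$. This holds if, for all $n\ge n_0$,
\[
f_n=\sum_{m\ge1}T^{m-1}\Pi_-R_{n+m}(f_{n+m})-\sum_{m=0}^{n-n_0-1}T^{-m-1}\Pi_+R_{n-m}(f_{n-m}).
\]
For large $n_0$, Steps 1 and 2 show that the right-hand side is a contraction on the set of sequences with $\sup_n2^{\gamma n}\|f_n\|_X\le1$. Its fixed point gives $w$ and \eqref{wbound}.
\end{proof}

Let $v_m$ be the solution which Proposition \ref{prop_local} associates with $Q_m$. By \eqref{err} and \eqref{wbound},
\begin{equation}\label{blowup}
(\mathcal S_{2^{-n}}v_m)(1)\to Q_m\quad\text{in }L^2_{\rm loc}(\R)\quad\text{as }n\to\infty .
\end{equation}
The profiles $Q_m$ have different winding numbers. So no two of the $v_m$ coincide on an interval $(0,T']$.

\begin{proof}[Proof of Theorem \ref{theorem_1}]
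Let $\varphi$ be the complex conjugate of $\widehat{u_+}$. By \eqref{wbound}, $\|w(t)\|\lesssim t^{\kappa+\gamma}$. The function $v_{\rm s}+h=\chi v_{\rm s}+(1-\chi)v_{\rm o}$ has a fixed compact support and is bounded by $C|x|^{-b}$. It converges pointwise to $\varphi$ for $x\ne0$ as $t\to+0$. Hence $v_m(t)\to\varphi$ in $L^2$.

Define $u_m$ by \eqref{pseudo}. It solves \eqref{NLS} for large $t$ and belongs to $C_tL^2\cap L^4_{t,\rm loc}L^\infty$. By \cite{Tsutsumi} it extends to a global solution. For every $u_+\in L^2$,
\[
\big\|e^{-itH_0}u_+-(it)^{-1/2}e^{ix^2/(2t)}\widehat{u_+}(x/t)\big\|\to0,\qquad t\to\infty,
\]
so each $u_m$ satisfies \eqref{scat}. The $u_m$ are distinct by \eqref{blowup}. The last assertion follows from the density of $\mathscr D_{A,\omega}$ in $H^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_2}]
Here $a=0$, so that $u_m=v_m$ solves \eqref{NLS} for $0<t\le T$, with $T$ small. We have
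\[
u_m=\varphi+(v_{\rm s}-\varphi_0)+w .
\]
Since $\gamma>1/2-\kappa$, \eqref{wbound} shows that $w(t)\to0$ in $H^1$ as $t\to+0$.

Let $0\le s<s_\sigma$. By \eqref{Qasym}, on the set $|y|\sim R\ge1$ the function $Q-\varphi_0$ has $L^2$ norm $O(R^{b-1/2})$ and $H^1$ norm $O(R^{b+1/2})$. Interpolating and summing over dyadic $R$, and using $\varphi_0\in H^s_{\rm loc}$, we get $Q-\varphi_0\in H^s$. Now
\[
v_{\rm s}(t,x)-\varphi_0(x)=t^{-b/2-i\omega}(Q-\varphi_0)(x/\sqrt t).
\]
This function is continuous in $t>0$ with values in $H^s$, and its norm is $O(t^{(s_\sigma-s)/2})$. Thus $u_m\in C([0,T];H^s)$ and $u_m(0)=\varphi$.

By \eqref{vs}, we have $\|u_m(t)\|_{L^\infty}\lesssim t^{-b/2}$ and $\|F(u_m(t))\|_{L^1}\lesssim t^{-(1+b)/2}$. The latter bound is integrable at $t=0$. For $t>0$, $u_m$ is an $L^2$ solution of a linear Schr\"odinger equation with a bounded real potential. So its mass is constant on $(0,T]$, and by continuity on $[0,T]$. Finally, the solutions are distinct on every interval $[0,T']$ by \eqref{blowup}.
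\end{proof}

\end{document}
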